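\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\br}{\bar\rho}
\newcommand{\bu}{\bar u}
\newcommand{\bk}{\bar\kappa}
\newcommand{\bM}{\bar M}
\newcommand{\bZ}{\bar Z}
\newcommand{\cs}{\mathsf c}
\newcommand{\eo}{\mathbf e_1}
\newcommand{\IA}{\mathsf A}
\newcommand{\IS}{\mathsf S}
\newcommand{\IP}{\mathsf P}
\newcommand{\D}{\mathcal D}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
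\newcommand{\ra}{\rangle}

\title[Riemann solutions with phase transitions]{Time-asymptotic stability of liquid--vapor Riemann solutions for the Navier--Stokes--Korteweg system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the isothermal Navier--Stokes--Korteweg system with a pressure of van der Waals type on $\R\times\T^{d-1}$, $d\le3$. We prove that the Riemann solutions near liquid--vapor equilibrium selected by the viscosity--capillarity criterion are time-asymptotically stable, up to shifts. Such a solution consists of two acoustic waves, each a shock or a rarefaction, and at most two moving phase boundaries of amplitude of order one. The perturbation is small in $H^3\times H^2$, and no mass or decay condition is imposed. For metastable data, the classical solution and the solution in which a new phase nucleates are both stable. Hence the vanishing viscosity--capillarity limit is not determined by the limit of the initial data. The proof combines the method of $a$-contraction with shifts with a modulation of the phase boundaries and a local decay estimate for the velocity.
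\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Van der Waals \cite{V94} and Korteweg \cite{K01} introduced density gradients into the theory of fluids in order to describe the thin layer that separates a liquid from its vapor. The resulting Navier--Stokes--Korteweg (NSK) system received its thermodynamic foundation in \cite{DS85}. Since the work of Slemrod \cite{S83}, it has been used to decide which moving phase boundaries are physically admissible.

This paper concerns the isothermal NSK system on $\Omega=\R\times\T^{d-1}$, $d\in\{1,2,3\}$:
\begin{equation}\label{NSK}
\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\rho\nabla M[\rho]=\dv S(\rho,\nabla u).
\end{aligned}
\end{equation}
Points of $\Omega$ are written $(x,y)$ with $x\in\R$. The torus has arbitrary fixed periods and carries the normalized measure. The unknowns are the density $\rho$ and the velocity $u$, and
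\[
M[\rho]=F'(\rho)-\kappa(\rho)\Delta\rho-\tfrac12\kappa'(\rho)|\nabla\rho|^2,\qquad
S(\rho,A)=\mu(\rho)(A+A^{T})+\lambda(\rho)(\operatorname{tr}A)\,\mathrm{Id}.
\]
The free energy $F$, the capillarity $\kappa$ and the viscosities $\mu,\lambda$ are smooth on an open interval $I\subset(0,\infty)$, with $\kappa>0$, $\mu>0$, $2\mu+d\lambda\ge0$ and $\nu:=2\mu+\lambda>0$. The pressure is $p=\rho F'-F$, and $\cs=\sqrt{p'}$ is the sound speed where $p'>0$. We assume that there are two densities $\alpha\ne\beta$ in $I$, the \emph{Maxwell states}, with the following properties.
\begin{itemize}
\item[(H1)] The graph of $F$ has a common tangent at $\alpha$ and $\beta$ and lies strictly above it in between. Moreover, $F''(\alpha)>0$ and $F''(\beta)>0$.
\item[(H2)] The function $\Gamma:=\cs'+\cs/\rho$ does not vanish at $\alpha$ or at $\beta$.
\end{itemize}
A van der Waals fluid satisfies (H1) at every subcritical temperature. Condition (H2) is genuine nonlinearity, of either sign: $\alpha$ and $\beta$ are not inflection points of $p$ as a function of $1/\rho$. We do not specify which of $\alpha,\beta$ is the liquid. Subtracting an affine function from $F$ does not change \eqref{NSK}, so we assume that $F=F'=0$ at $\alpha$ and $\beta$.

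We are interested in the large-time behavior of solutions with far-field states $(\rho_\pm,u_\pm\eo)$ as $x\to\pm\infty$. It is expected to be described by the Riemann problem
\begin{equation}\label{Euler}
\rho_t+(\rho u)_x=0,\quad(\rho u)_t+(\rho u^2+p(\rho))_x=0,\qquad (\rho,u)(0,x)=U_\pm:=(\rho_\pm,u_\pm)\ \text{ for }\pm x>0.
\end{equation}
This system is of mixed type, since $p'<0$ somewhere between $\alpha$ and $\beta$. A planar traveling wave of \eqref{NSK} with speed $s$ has a constant mass flux $j$ and satisfies
\begin{equation}\label{TW}
u=s+\frac j\rho,\qquad P[\rho]+\frac{j^2}{\rho}-j\nu(\rho)\Big(\frac1\rho\Big)'=\Pi
\end{equation}
for some constant $\Pi$. Here
\[
P[\rho]:=p(\rho)-\rho\kappa(\rho)\rho''+\tfrac12\big(\kappa(\rho)-\rho\kappa'(\rho)\big)(\rho')^2,\qquad P[\rho]'=\rho\,M[\rho]'.
\]
By a \emph{phase boundary} we mean a jump between a state near $(\alpha,0)$ and a state near $(\beta,0)$, in either order, which has a monotone profile solving \eqref{TW}. This is the viscosity--capillarity criterion. A phase boundary is subsonic on both sides, so it violates the Lax inequalities, and its amplitude is not small. By Galilean invariance, there is no loss in taking the equilibrium velocity to be zero.

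\begin{definition}\label{def:pattern}
Let $N\in\{0,1,2\}$ and $\delta>0$. A \emph{$\delta$-pattern with $N$ phase boundaries} is a self-similar solution of \eqref{Euler} with constant states $U_0=U_-,U_1,\dots,U_{N+2}=U_+$ and waves $i=0,\dots,N+1$, the $i$-th joining $U_i$ to $U_{i+1}$, such that:
\begin{enumerate}
\item each $U_i$ is within distance $\delta$ of $(\alpha,0)$ or of $(\beta,0)$;
\item the waves $0$ and $N+1$ belong to the first and the second family, respectively, and each is a Lax shock or a rarefaction (possibly trivial) between states near the same Maxwell state;
\item the waves $1,\dots,N$ are phase boundaries, with speeds $s_1<s_2$ if $N=2$.
\end{enumerate}
\end{definition}

These patterns solve the Riemann problem for all data near equilibrium. Statements of the following kind are classical \cite{Sh86,F92,L02}. The version we need is proved in Appendix \ref{app:A}.

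\begin{proposition}\label{prop:RP}
Let $U_\pm$ be within a sufficiently small distance $\delta$ of the states indicated below. Among patterns of small size, the following holds.
\begin{enumerate}
\item If $U_-$ is near $(\alpha,0)$ and $U_+$ is near $(\beta,0)$, there is exactly one pattern, and it has $N=1$.
\item If both $U_\pm$ are near $(\alpha,0)$, there is exactly one pattern with $N=0$. Let $\rho_m$ be its middle density. A pattern with $N=2$ exists if and only if $\rho_m$ is metastable, that is, $(\rho_m-\alpha)(\beta-\alpha)>0$. It is then unique.
\end{enumerate}
All of these are $C\delta$-patterns. Three consecutive phase boundaries cannot have increasing speeds.
\end{proposition}

\subsection{Related works}
The viscosity--capillarity criterion produces a kinetic relation between the mass flux and the pressure at a phase boundary \cite{S83,AK91,T93,B99}. It does not make the Riemann solution unique, as Shearer observed \cite{Sh86}, and for this reason sharp-interface theories add a nucleation criterion \cite{AK91,L02}. Whether the admissible Riemann solutions attract the solutions of the viscous--capillary equations was investigated numerically in \cite{AC91}. The computations in \cite{AMPZ96} for other systems suggest that multiple Riemann solutions correspond to different large-time attractors.

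The rigorous stability theory has dealt with a single interface. Zumbrun \cite{Z00} proved the spectral stability of profiles near equilibrium for Slemrod's one-dimensional model. Howard and Zumbrun \cite{HZ06} deduced their nonlinear stability under perturbations bounded by a small multiple of $(1+|x|)^{-3/2}$. Their proof uses pointwise Green function bounds and a one-dimensional reduction to a strictly parabolic system. This is the closest earlier result on phase boundaries, and in it the far-field states are exactly the end states of one profile. We also refer to \cite{BDDJ05} for orbital stability without viscosity, to \cite{GKT26} for energetically stable equilibria of the NSK system, and to \cite{HK93,CPSW26} for stationary phase mixtures without capillarity.

Superpositions of shocks and rarefactions became accessible through the method of $a$-contraction with shifts of Kang and Vasseur \cite{KV16,KV21}. For the Navier--Stokes equations, see \cite{KVW23} for a shock and a rarefaction, \cite{HKK23} for two shocks, and \cite{WW22} for planar shocks in $\R\times\T^2$. Han, Kang, Kim and Lee \cite{HKKL25} brought the method to the NSK system with a monotone pressure, and Han and Kim \cite{HK25} treated the composite of a rarefaction and a viscous-dispersive shock. Recent extensions cover heat-conducting capillary fluids \cite{HK26}, general viscous systems \cite{M25,KMV26}, and shocks of Oleinik--Liu type for non-convex fluxes \cite{EHK26,HWZ26}. In these works the inviscid equations are hyperbolic along the wave pattern, and no wave is undercompressive.

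\subsection{Main theorem}
To our knowledge, no stability result was available for a Riemann solution in which a phase boundary is accompanied by another wave, although by Proposition \ref{prop:RP} this is the generic situation. We prove stability for all patterns near equilibrium.

Fix a $\delta$-pattern. Let $\IA=\{0,N+1\}$ index the acoustic waves, $\IS\subset\IA$ the shocks, and $\IP=\{1,\dots,N\}$ the phase boundaries. Choose initial positions with
\begin{equation}\label{positions}
x_0\le x_1\le\dots\le x_{N+1},\qquad\text{and}\qquad x_2-x_1\ge\frac{2}{s_2-s_1}\quad\text{if }N=2 .
\end{equation}
For $i\in\IS\cup\IP$, let $(\rho^i,u^i)$ be the profile \eqref{TW} of the $i$-th wave, with its density taking the mean of its end values at
\[
\xi_i(t)=x_i+s_it+X_i(t),
\]
where $s_i$ is the speed and $X_i$ is a shift. For a rarefaction, let $w_l\le w_r$ be the speeds of its edges, and let $w$ solve
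\begin{equation}\label{Burgers}
w_t+ww_x=0,\qquad w(0,x)=w_0(x):=\frac{w_r+w_l}2+\frac{w_r-w_l}2\tanh(x-x_i).
\end{equation}
As in \cite{MN86}, let $(\rho^i,u^i)(t,x)$ be the point of the rarefaction curve with characteristic speed $w(t,x)$. We write $V^i=(\rho^i,m^i)$ with $m^i=\rho^iu^i$, and $V_i$ for the state $U_i$ in the same variables. The composite wave is
\begin{equation}\label{composite}
\bar V=(\br,\bar m):=\sum_{i=0}^{N+1}V^i-\sum_{i=1}^{N+1}V_i,\qquad \bu:=\bar m/\br .
\end{equation}
Its value at $t=0$ with zero shifts is denoted by $(\br^{\rm in},\bu^{\rm in})$.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}. There are constants $\delta_*,\e_*,C>0$ with the following property. Take any $\delta$-pattern with $\delta\le\delta_*$, any positions satisfying \eqref{positions}, and any initial data with
\[
E_0:=\|\rho^{\rm in}-\br^{\rm in}\|_{H^3(\Omega)}+\|u^{\rm in}-\bu^{\rm in}\eo\|_{H^2(\Omega)}\le\e_* .
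\]
Then \eqref{NSK} has a unique global strong solution. There are $C^1$ shifts $X_i$, $i\in\IS\cup\IP$, with $|X_i(0)|\le CE_0$, such that $\phi=\rho-\br$ and $\psi=u-\bu\eo$ satisfy
\begin{equation}\label{main-bound}
\sup_{t\ge0}\big(\|\phi\|_{H^3}^2+\|\psi\|_{H^2}^2\big)+\int_0^\infty\big(\|\nabla\phi\|_{H^3}^2+\|\nabla\psi\|_{H^2}^2\big)\,dt\le C\big(E_0^2+\delta^{1/3}\big)
\end{equation}
and
\begin{equation}\label{main-limit}
\lim_{t\to\infty}\Big(\|\phi(t)\|_{W^{1,\infty}}+\|\psi(t)\|_{L^\infty}+\sum_i|\dot X_i(t)|\Big)=0 .
\end{equation}
\end{theorem}

By scaling, the theorem gives a sharp-interface limit.

\begin{corollary}\label{cor}
Let $d=1$, and replace $(\mu,\lambda,\kappa)$ in \eqref{NSK} by $(\ell\mu,\ell\lambda,\ell^2\kappa)$. For each $\delta$-pattern with $\delta\le\delta_*$ there are uniformly bounded global strong solutions $(\rho^\ell,u^\ell)$, $\ell>0$, such that as $\ell\to0$:
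\begin{enumerate}
\item the $L^2(\R)$-distance of the initial data from the Riemann data tends to zero, and so does the initial capillary energy;
\item $(\rho^\ell,u^\ell)$ converges to the pattern, locally uniformly in $\{t>0\}$ away from its jumps.
\end{enumerate}
In particular, in the metastable case of Proposition \ref{prop:RP}\,(2), two families of solutions have the same limiting data and different limits.
\end{corollary}

\begin{remark}
(1) The smooth rarefaction converges uniformly to the centered fan \cite{MN86}, and $X_i(t)=o(t)$. Thus the solution approaches the Riemann solution with its jumps replaced by profiles, and the phase boundaries asymptotically move at the speeds given by the kinetic relation.

(2) There is no spectral hypothesis, no relation between viscosity and capillarity, and no relation between the strengths of the waves.

(3) For $N=0$ and $d=1$, the corresponding result for a $\gamma$-law gas with a shock and a rarefaction is in \cite{HK25}, with one derivative less. The new cases are $N=1$ and $N=2$. We do not treat phase boundaries far from equilibrium, and we do not claim that the shifts converge.
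\end{remark}

From \cite{HKKL25,HK25} we take the idea of applying $a$-contraction to an entropy that contains the capillary energy, and of recovering the dissipation of the density from a cross term. Two new difficulties appear. First, the entropy is not convex inside a phase boundary. We use the relative energy of \cite{GLT17}, which is coercive only after integration and only modulo translations, and we fix the position of each boundary by an orthogonality condition. Second, moving a boundary produces terms that involve the undifferentiated velocity perturbation at the boundary. At a Lax shock such terms are controlled by compressivity, which a phase boundary lacks. We control them by the propagation of sound away from the boundary, through the functional $\int\theta\phi\psi_1/\br$ with a bounded increasing function $\theta$. Multipliers of this Morawetz or virial type are familiar from the theory of kinks in dispersive equations \cite{KMM17}.

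Section \ref{sec:2} describes the elementary waves and the equations for the perturbation. Section \ref{sec:3} defines the shifts, states the a priori estimate and deduces the main results from it. The a priori estimate is proved in Sections \ref{sec:4} and \ref{sec:5}. Appendix \ref{app:A} contains the constructions of the waves, and Appendix \ref{app:B} a linear estimate and the local existence.

\section{Preliminaries}\label{sec:2}

Throughout, $\delta$ is small. The proofs of Lemmas \ref{lem:pb}--\ref{lem:shock} are in Appendix \ref{app:A}.

\subsection{Phase boundaries}

\begin{lemma}\label{lem:pb}
For small $|j|$ there are smooth functions $\Pi(j)$ and $r^\pm(j)$ with
\[
\Pi(0)=0,\qquad r^-(0)=\alpha,\qquad r^+(0)=\beta,\qquad(\beta-\alpha)\Pi'(0)>0,
\]
such that \eqref{TW} with $\Pi=\Pi(j)$ has a strictly monotone solution $R_j$ with $R_j(\pm\infty)=r^\pm(j)$. For small $(j,\Pi)$, these are, up to translation, the only monotone solutions going from a state near $\alpha$ to a state near $\beta$. With $R_j(0)=\frac12(r^-(j)+r^+(j))$, there is $c_1>0$ such that
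\[
\|R_j-R_0\|_{W^{6,\infty}}\le C|j|,\qquad |R_j^{(k)}(\xi)|\le Ce^{-c_1|\xi|}\quad(1\le k\le6),\qquad |M[R_j]'(\xi)|\le C|j|e^{-c_1|\xi|}.
\]
\end{lemma}

The phase boundaries from $\beta$ to $\alpha$ are the mirror images $R_j(-\xi)$, with mass flux $-j$. In a $\delta$-pattern, the first equation of \eqref{TW} shows that the mass flux and the speed of each phase boundary are $O(\delta)$.

\subsection{Rarefaction waves and viscous-dispersive shocks}
For $i\in\IA$, let $\rho_i^*\in\{\alpha,\beta\}$ be the Maxwell state near the $i$-th wave. Let $\cs_i,\Gamma_i,\nu_i$ be the values of $\cs,\Gamma,\nu$ at $\rho_i^*$. We set
\[
\iota_0=-1,\quad\iota_{N+1}=1,\qquad k_i=\rho_i^*|\Gamma_i|,\qquad \gamma_i=|\rho^i_x|,\qquad\gamma=\sum_{i\in\IA}\gamma_i,\qquad\delta_i=\int_\R\gamma_i\,dx\le2\delta,
\]
and
\[
\Theta(t)=\min\{\delta,1/t\},\qquad\text{so that}\qquad\int_0^\infty\Theta^{4/3}\,dt=4\delta^{1/3}.
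\]

\begin{lemma}\label{lem:rare}
A smooth rarefaction $V^i$ solves the Euler equations and satisfies $\iota_i\Gamma_i\rho^i_x\ge0$ and $\rho^i_t=-m^i_x=-(\iota_i\cs_i+O(\delta))\rho^i_x$. Moreover,
\begin{gather*}
\gamma_i\le C\Theta,\qquad \gamma_i\le C\delta_i\exp\big(-2\operatorname{dist}(x-x_i,[w_lt,w_rt])\big),\\
|\pa_x^kV^i|\le C\gamma_i\quad(1\le k\le6),\qquad\|\pa_x^kV^i\|_{L^1\cap L^\infty(\R)}\le C\Theta\quad(2\le k\le6).
\end{gather*}
\end{lemma}

\begin{lemma}\label{lem:shock}
Each shock $i\in\IS$ has a profile with $\iota_i\Gamma_i\rho^i_x<0$, and $s_i=\iota_i\cs_i+O(\delta)$. With $\mathsf y=\delta_i^{-1}\int_{-\infty}^x\gamma_i\in(0,1)$,
\begin{equation}\label{logistic}
\mathsf y_x=\frac{k_i\delta_i}{\nu_i}\,\mathsf y(1-\mathsf y)(1+O(\delta)).
\end{equation}
Moreover, $\gamma_i\le C\delta_i^2e^{-c\delta_i|x-\xi_i|}$ and $|\pa_x^kV^i|\le C\delta\gamma_i$ for $2\le k\le6$.
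\end{lemma}

\subsection{Equations for the composite wave and the perturbation}
Let $\mathcal F[V]=m^2/\rho+P[\rho]-\nu(\rho)(m/\rho)_x$ be the momentum flux of a planar flow. Since $m^i_x=s_i\rho^i_x$ for $i\in\IS\cup\IP$, adding the equations of the single waves gives
\begin{equation}\label{eq-composite}
\br_t+(\br\bu)_x=-g,\qquad \br(\bu_t+\bu\bu_x)+\br\bM_x=(\nu(\br)\bu_x)_x-h+Q .
\end{equation}
Here $\bM=M[\br]$ and
\begin{gather*}
g=\sum_{i\in\IS\cup\IP}\dot X_i\rho^i_x,\qquad h=\sum_{i\in\IS\cup\IP}\dot X_i(s_i-\bu)\rho^i_x,\\
Q=\mathcal F[\bar V]_x-\sum_{i=0}^{N+1}\mathcal F[V^i]_x+\sum_{i\in\IA\setminus\IS}\big(P[\rho^i]-p(\rho^i)-\nu(\rho^i)u^i_x\big)_x .
\end{gather*}
Write $M=M[\rho]$. Subtracting \eqref{eq-composite} from \eqref{NSK}, we find
\begin{equation}\label{eq-pert}
\begin{aligned}
&\phi_t+\dv(\br\psi+\phi u)=g,\\
&\psi_t+u\cdot\nabla\psi+\nabla(M-\bM)=\rho^{-1}\dv S(\rho,\nabla\psi)+\mathcal R,
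\end{aligned}
\end{equation}
where
\[
\mathcal R=\Big(\frac{h-Q}{\br}-\bu_x\psi_1\Big)\eo+\mathcal V,\qquad
\mathcal V=\frac1\rho\dv S(\rho,\nabla(\bu\eo))-\frac1{\br}\dv S(\br,\nabla(\bu\eo)).
\]

\subsection{Relative quantities}
Put $W(\rho,q)=F(\rho)+\frac12\kappa(\rho)|q|^2$, $Z=(\rho,\nabla\rho)$ and $\bZ=(\br,\nabla\br)$. The relative entropy is
\[
\eta=\tfrac12\rho|\psi|^2+W(Z|\bZ),\qquad W(Z|\bZ)=W(Z)-W(\bZ)-DW(\bZ)\cdot(Z-\bZ).
\]
We also use
\[
B=\kappa(\rho)\nabla\rho-\kappa(\br)\nabla\br,\qquad\mathcal T=DW(Z)-DW(\bZ)-D^2W(\bZ)(Z-\bZ).
\]
The second variation of $\int W$ at $\br$, which is also the linearization of $M$ at $\br$, is
\[
Lf=-\dv(\bk\nabla f)+\bar qf,\qquad\bk=\kappa(\br),\qquad\bar q=F''(\br)-\kappa'(\br)\br_{xx}-\tfrac12\kappa''(\br)\br_x^2 .
\]
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of $L^2(\Omega)$.

\begin{lemma}\label{lem:static}
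Let $L_0$ be the operator $L$ with $\br$ replaced by $R_0$. Then
\[
\la L_0f,f\ra\ge c\|f\|_{H^1}^2-C\la f,R_0'\ra^2\qquad\text{for all }f\in H^1(\Omega).
\]
\end{lemma}

\begin{proof}
We have $L_0R_0'=M[R_0]'=0$, and $R_0'$ has no zeros. On $L^2(\R)$, the essential spectrum of $L_0$ starts at $\min\{F''(\alpha),F''(\beta)\}>0$. By Sturm--Liouville theory, $0$ is a simple isolated eigenvalue and the bottom of the spectrum. This gives the inequality with $\|f\|^2$ in place of $\|f\|_{H^1}^2$ for the $y$-average of $f$. For the remaining part of $f$ we use $\int\kappa(R_0)|\nabla_yf|^2$ and the Poincar\'e inequality on the torus. Finally, we add a small multiple of $\la L_0f,f\ra\ge c\|\nabla f\|^2-C\|f\|^2$.
\end{proof}

The quadratic form $S(\rho,A):A$ is nonnegative. For $d\ge2$ it dominates the square of the trace-free symmetric part of $A$, and for $d=1$ it equals $\nu A^2$. Integration by parts therefore gives
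\begin{equation}\label{Korn}
\int_\Omega S(\br,\nabla\Psi):\nabla\Psi\ge c\|\nabla\Psi\|^2\qquad\text{for all }\Psi\in H^1(\Omega),
\end{equation}
as long as $\br$ takes values in a fixed compact subset of $I$.

\section{A priori estimate and proof of Theorem \ref{thm:main}}\label{sec:3}

\subsection{Local existence}
Strong solutions are understood in the space
\[
\mathcal X_T=C([0,T];H^3\times H^2)\cap L^2(0,T;H^4\times H^3)\cap H^1(0,T;H^2\times H^1).
\]

\begin{proposition}\label{prop:local}
Let $(\underline\rho,\underline u)(x)$ be bounded, with $\underline\rho$ taking values in a compact subset of $I$ and $(\underline\rho_x,\underline u_x)\in H^5(\R)$. There are $\e_2,T_0>0$, depending only on these bounds, such that initial data within distance $\e_2$ of $(\underline\rho,\underline u\eo)$ in $H^3\times H^2$ give rise to a unique solution of \eqref{NSK} with $(\rho-\underline\rho,u-\underline u\eo)\in\mathcal X_{T_0}$.
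\end{proposition}

The proof is standard, see for instance \cite{DD01}, and is recalled in Appendix \ref{app:B}.

\subsection{Construction of the weight and the shifts}
Let $K\ge1$ be a constant, which will be fixed in Section \ref{sec:leading}. The weight is
\begin{equation}\label{weight}
a(t,x)=1+K\sum_{i\in\IA}\iota_i\int_{-\infty}^x\gamma_i,\qquad\text{so that}\qquad|a-1|\le4K\delta .
\end{equation}
It does not vary with the phase boundaries. The shocks are shifted by
\begin{equation}\label{shift-S}
\dot X_i=-\frac K{\delta_i}Y_i,\qquad Y_i:=\int_\Omega\rho^i_x\Big(\frac{\cs_i^2}{\rho_i^*}\phi+\iota_i\cs_i\psi_1\Big),\qquad X_i(0)=0\qquad(i\in\IS).
\end{equation}
The phase boundaries are shifted so that
\begin{equation}\label{orth}
\la\phi(t),\rho^i_x(t)\ra=0\qquad(i\in\IP).
\end{equation}
By \eqref{eq-pert}$_1$, the time derivative of \eqref{orth} is
\begin{equation}\label{shift-P}
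\sum_{l\in\IS\cup\IP}\dot X_l\la\rho^l_x,\rho^i_x\ra-\dot X_i\la\phi,\rho^i_{xx}\ra=\big\la(s_i-u_1)\phi-\br\psi_1,\rho^i_{xx}\big\ra\qquad(i\in\IP).
\end{equation}
Suppose that $\delta$ and $\|\phi\|$ are small and that, if $N=2$, $\xi_2-\xi_1$ is large. Then the matrix that multiplies $(\dot X_l)_{l\in\IP}$ is close to $\|R_0'\|^2\,\mathrm{Id}$. The same matrix is the Jacobian of \eqref{orth} with respect to $(X_l)_{l\in\IP}$. By \eqref{positions} and the inverse function theorem, there are $X_i(0)=O(E_0)$, $i\in\IP$, for which \eqref{orth} holds at $t=0$. With these initial values, \eqref{shift-S} and \eqref{shift-P} form an ODE whose right-hand side is continuous in $t$ and locally Lipschitz in $X$. It has a unique $C^1$ solution as long as the above conditions hold. This solution satisfies \eqref{orth} and
\begin{equation}\label{X-bound}
|\dot X_i|\le C\|(\phi,\psi)\|_{L^\infty}\qquad(i\in\IS\cup\IP).
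\end{equation}

\subsection{A priori estimate}
To measure the perturbation near the phase boundaries, we set
\[
\omega_i=\operatorname{sech}\big(\sigma(x-\xi_i(t))\big),\qquad\omega=\sum_{i\in\IP}\omega_i,
\]
where $\sigma\in(0,c_1/4]$ is a constant fixed in Lemma \ref{lem:coercive}. The good terms are
\begin{gather*}
G=\int_\Omega\gamma(\phi^2+|\psi|^2),\qquad\D_0=\|\nabla\psi\|^2+G+\sum_{i\in\IS}\delta_i\dot X_i^2,\\
\D=\D_0+\|\nabla\phi\|_{H^3}^2+\|\nabla\psi\|_{H^2}^2+\|\omega\psi_1\|^2+\sum_{i\in\IP}\dot X_i^2 .
\end{gather*}
Let $E(t)=\|\phi(t)\|_{H^3}+\|\psi(t)\|_{H^2}$.

\begin{proposition}\label{prop:apriori}
There are $K,\sigma,\delta_*,\e_1,C_0>0$ with the following property. Consider a $\delta$-pattern with $\delta\le\delta_*$, positions satisfying \eqref{positions}, a strong solution on $[0,T]$, and $C^1$ shifts satisfying \eqref{shift-S}, \eqref{orth} and $|X_i(0)|\le1$. If
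\begin{equation}\label{smallness}
\sup_{[0,T]}E\le\e_1,\qquad\int_0^T\D\,dt\le1,
\end{equation}
then
\begin{equation}\label{apriori}
\sup_{[0,T]}E^2+\int_0^T\D\,dt\le C_0\big(E(0)^2+\delta^{1/3}\big).
\end{equation}
Moreover, \eqref{X-bound} holds on $[0,T]$, and $\|\phi_t\|+\|\psi_t\|\le C_0(\sqrt\D+\Theta)$.
\end{proposition}

\subsection{Global existence}
Since $X(0)=O(E_0)$, we have $E(0)\le CE_0$. We may take $\e_1\le\e_2$, and we decrease $\delta_*$ and $\e_*$ so that the right-hand side of \eqref{apriori} is at most $\e_1^2/4$. Let $T_M>0$ be the supremum of the times $T$ such that the solution and the shifts exist on $[0,T]$ and satisfy \eqref{smallness}. On $[0,T_M)$, Proposition \ref{prop:apriori} improves both bounds in \eqref{smallness}. By Lemma \ref{lem:interaction} below, the phase boundaries stay far apart and the composite wave satisfies the assumptions of Proposition \ref{prop:local} uniformly in time. If $T_M$ were finite, that proposition and the ODE for the shifts would extend the solution beyond $T_M$ with \eqref{smallness} still valid. Hence $T_M=\infty$, and \eqref{main-bound} follows.

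\subsection{Time-asymptotic behavior}
The function $\mathsf g(t)=\|\nabla\phi\|^2+\|\nabla\psi\|^2$ is integrable on $(0,\infty)$. So is its derivative, because
\[
|\mathsf g'|\le2\|\Delta\phi\|\|\phi_t\|+2\|\Delta\psi\|\|\psi_t\|\le C(\D+\Theta^2).
\]
Therefore $\mathsf g(t)\to0$. For $d\le3$ we have $\|f\|_{L^\infty}^2\le C\|\nabla f\|\|f\|_{H^2}$ on $\Omega$, and $\|\nabla^2\phi\|^2\le\|\nabla\phi\|\|\nabla^3\phi\|$. Together with \eqref{main-bound} and \eqref{X-bound}, this yields \eqref{main-limit}. Theorem \ref{thm:main} is thus reduced to Proposition \ref{prop:apriori}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $(\rho,u)$ be the solution of Theorem \ref{thm:main} with $E_0=0$, and set $(\rho^\ell,u^\ell)(t,x)=(\rho,u)(t/\ell,x/\ell)$. This solves the rescaled system. The initial composite wave tends to $U_\pm$ exponentially. Hence the squared $L^2$-distance from the Riemann data and $\ell^2\|\rho^\ell_x(0)\|^2$ are both $O(\ell)$. Since $\dot X_i\to0$, we have $\ell\xi_i(t/\ell)\to s_it$ locally uniformly. The rescaled composite wave therefore converges to the pattern as stated. The rescaled perturbation tends to zero uniformly on $\{t\ge t_0\}$ for each $t_0>0$, by \eqref{main-limit}.
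\end{proof}

\subsection{Notations}
In Sections \ref{sec:4} and \ref{sec:5} we work under the hypotheses of Proposition \ref{prop:apriori}.
\begin{enumerate}
\item The constants $c,C$ may depend on $K$ and $\sigma$, but not on $\delta,\e_1,T$, the pattern or the positions. Constants denoted by $C_*$ are also independent of $K$ and $\sigma$. We choose $\delta_*$ and $\e_1$ last.
\item We set $\vt=\sqrt\delta+\e_1$. A quantity is \emph{negligible} if its absolute value is at most $C(\vt\D+\Theta^{4/3})$. We write $\simeq$ and $\preceq$ for $=$ and $\le$ up to a negligible quantity.
\item Integrals without a domain are over $\Omega$, and $\int_J$ means $\int_{J\times\T^{d-1}}$. We write $\psi=(\psi_1,\psi')$ and
\[
z_0=|\phi|+|\psi|,\qquad z_1=|\nabla\phi|+|\nabla^2\phi|+|\nabla\psi| .
\]
\end{enumerate}
The Sobolev inequality gives $\|\phi\|_{W^{1,\infty}}+\|\psi\|_{L^\infty}\le C\e_1$, which we use without comment.

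\section{Estimate on the weighted relative entropy}\label{sec:4}

This section is devoted to the following estimate.

\begin{lemma}\label{lem:main}
For suitable $K$ and $\sigma$, the functional $\mathcal E=\int a\eta$ is equivalent to $\|\phi\|_{H^1}^2+\|\psi\|^2$, and
\[
\frac{d\mathcal E}{dt}+c\D_0\preceq0 .
\]
\end{lemma}

\subsection{Wave interaction estimates}
We divide the line into intervals, each of which is occupied by one wave.

\begin{lemma}\label{lem:interaction}
If $N=2$ and $\mathsf s=s_2-s_1$, then $\xi_2-\xi_1\ge\frac12(\mathsf s^{-1}+\mathsf st)\ge c/\delta$. In all cases \eqref{X-bound} holds, and there is a partition of $\R$ into intervals $J_0(t),\dots,J_{N+1}(t)$ such that
\begin{equation}\label{cells}
\|\pa_x^kV^i\|_{L^1\cap L^\infty(\R\setminus J_i)}\le C\Theta\quad(1\le k\le6),\qquad\|\bar V-V^i\|_{W^{6,\infty}(J_i)}\le C\Theta,
\end{equation}
and $\operatorname{dist}(\xi_i,\R\setminus J_i)\ge c/\delta$ for $i\in\IP$. Moreover,
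\begin{equation}\label{Q-est}
\|Q\|_{L^1(\R)}+\|Q\|_{H^1(\R)}\le C\Theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $N=2$. By \eqref{smallness} and the Cauchy--Schwarz inequality,
\[
|X_2-X_1|\le2+\sqrt{2t}\le2+\mathsf s^{-1}+\tfrac12\mathsf st .
\]
Since $0<\mathsf s\le C\delta$, the first claim follows from \eqref{positions}. Hence \eqref{X-bound} holds and $|\dot X_i|\le C\e_1$.

Let $c_0=\frac14\min\{\cs(\alpha),\cs(\beta)\}$ and $J_{N+1}=(x_{N+1}+\delta^{-1}+c_0t,\infty)$. If $N=0$, let $J_0$ be its complement. Otherwise let $J_0=(-\infty,x_0-\delta^{-1}-c_0t)$. The remaining interval is $J_1$ if $N=1$, and it is divided at $\frac12(\xi_1+\xi_2)$ into $J_1$ and $J_2$ if $N=2$.

The center or fan of wave $0$ lies to the left of $x_0-2c_0t$. By Lemmas \ref{lem:rare} and \ref{lem:shock}, for every $r\in\R$ the $L^1\cap L^\infty$-norm of $\pa_x^kV^0$ on $\{x>x_0-2c_0t+r\}$ is at most $C\delta_0e^{-c\delta_0r}$. With $r=c_0t-\delta^{-1}$ and $\delta_0\le2\delta$, this is at most $C\delta_0e^{-c\delta_0t}\le C\Theta$. Wave $N+1$ is treated in the same way. For $i\in\IP$, the distance from $\xi_i$ to an endpoint of $J_i$ is at least $c(\delta^{-1}+t)$ or $c(\mathsf s^{-1}+\mathsf st)$. By Lemma \ref{lem:pb}, the corresponding tails are at most $C\delta e^{-ct}$ or $C\mathsf se^{-c\mathsf st}$, and both are bounded by $C\Theta$. This proves the first bound in \eqref{cells}. On $J_i$ we have
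\[
\bar V-V^i=\sum_{l<i}(V^l-V_{l+1})+\sum_{l>i}(V^l-V_l),
\]
so the second bound follows from the first by integration.

In particular, $\br$ stays within $O(\delta)$ of the segment between $\alpha$ and $\beta$. The flux $\mathcal F[V]$ is a smooth function of $(V,V_x,V_{xx})$. Hence on $J_i$, for $k=1,2$,
\[
\big|\pa_x^k(\mathcal F[\bar V]-\mathcal F[V^i])\big|+\sum_{l\ne i}\big|\pa_x^k\mathcal F[V^l]\big|\le C\sum_{n=1}^4\Big(\Theta|\pa_x^nV^i|+\sum_{l\ne i}|\pa_x^nV^l|\Big).
\]
The right-hand side is $O(\Theta)$ in $L^1\cap L^\infty(J_i)$. The last sum in the definition of $Q$ and its derivative are $O(\Theta)$ in $L^1\cap L^\infty$ by Lemma \ref{lem:rare}. This proves \eqref{Q-est}.
\end{proof}

For $i\in\IP$ we have $|\pa_x^k\rho^i|\le C\omega_i^4$ for $1\le k\le6$, and $m^i_x=s_i\rho^i_x$ with $s_i=O(\delta)$. Consequently $\gamma+|\bu|\le C\delta$ and, for $1\le k\le5$,
\begin{equation}\label{pointwise}
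|\pa_x^k\br|\le C(\gamma+\omega^2),\qquad|\pa_x^k\bu|\le C(\gamma+\delta\omega^2),\qquad|\pa_t\pa_x^{k-1}\br|\le C(\gamma+\vt\omega^2).
\end{equation}
Outside $J_i$ we have $\omega_i\le C\delta$. The linearization of $M$ at $\rho^i$ maps $\rho^i_x$ to $M[\rho^i]_x$. Thus \eqref{cells} and Lemma \ref{lem:pb} give
\begin{equation}\label{almost-kernel}
\omega_i|\pa_x^k(\br-\rho^i)|\le C\delta\quad(0\le k\le5),\qquad|L\rho^i_x|\le C\delta\omega_i^2\qquad(i\in\IP).
\end{equation}

\subsection{Estimates near the phase boundaries}
Let $\chi=\chi(x)$ satisfy $|\chi|\le C\omega_i^2$ and $|\int_\R\chi\,dx|\ge c$. Then
\begin{equation}\label{Poincare}
\|\omega_if\|\le C\big(\|\nabla f\|+|\la f,\chi\ra|\big)\qquad\text{whenever }\nabla f\in L^2(\Omega).
\end{equation}
Indeed, the $y$-average $f^\circ$ satisfies $|f^\circ(x)-f^\circ(\xi_i)|\le|x-\xi_i|^{1/2}\|\nabla f\|$, and $\|f-f^\circ\|\le C\|\nabla f\|$. Taking $\chi=\rho^i_x$ and using \eqref{orth}, we obtain
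\begin{equation}\label{local-phi}
\|\omega\phi\|\le C\|\nabla\phi\| .
\end{equation}
Bounds similar to those of the next lemma are used for the Cahn--Hilliard kink in \cite{OW14}.

\begin{lemma}\label{lem:coercive}
For all $f\in H^1(\Omega)$,
\begin{equation}\label{coercive}
\la Lf,f\ra\ge C_*^{-1}\|f\|_{H^1}^2-C_*\sum_{i\in\IP}\la f,\rho^i_x\ra^2 .
\end{equation}
If $\sigma$ is a sufficiently small constant, then
\begin{equation}\label{gradL}
\|\nabla\phi\|\le C\|\nabla L\phi\|+C\vt\sqrt\D .
\end{equation}
\end{lemma}

\begin{proof}
For $N=0$, the coefficients of $L$ are within $O(\delta)$ of positive constants, and \eqref{coercive} is clear. For $N=1$, take $\chi_1=1$. For $N=2$, take functions $\chi_1,\chi_2$ of $x$ with $\chi_1^2+\chi_2^2=1$, $\chi_i(\xi_i)=1$ and $|\chi_i'|\le C_*\delta$, which vary only in the middle third of $[\xi_1,\xi_2]$. Then
\[
\la Lf,f\ra=\sum_i\la L(\chi_if),\chi_if\ra-\sum_i\int\bk(\chi_i')^2f^2 .
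\]
On the support of $\chi_i$, the function $\br$ is within $O(\delta)$ of $\hat R^i:=R_0(\pm(x-\xi_i))$ in $W^{2,\infty}$. Also $\|\chi_i\hat R^i_x-\rho^i_x\|\le C_*\sqrt\delta$. Applying Lemma \ref{lem:static} to each $\chi_if$ gives \eqref{coercive}.

Next, $|\omega_x|\le\sigma\omega$, so that $|1-\omega(\xi_i)/\omega(x)|\le e^{\sigma|x-\xi_i|}-1$. By \eqref{orth},
\[
|\la\omega\phi,\rho^i_x\ra|=\big|\big\la\omega\phi,(1-\omega(\xi_i)/\omega)\rho^i_x\big\ra\big|\le C_*\sigma\|\omega\phi\| .
\]
We apply \eqref{coercive} to $\omega\phi$ and use $\la L\phi,\omega^2\phi\ra=\la L(\omega\phi),\omega\phi\ra-\int\bk\omega_x^2\phi^2$. For a small $\sigma$, which we now fix, this gives $\|\omega\phi\|_{H^1}\le C\|\omega L\phi\|$. By \eqref{almost-kernel}, $|\la L\phi,\rho^i_x\ra|\le C\delta\|\omega\phi\|$. So \eqref{Poincare}, applied to $L\phi$, yields
\begin{equation}\label{local-L}
\|\omega\phi\|+\|\omega\nabla\phi\|\le C\|\nabla L\phi\| .
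\end{equation}
Finally,
\[
\la\nabla L\phi,\nabla\phi\ra=\sum_k\la L\pa_k\phi,\pa_k\phi\ra+\int\big(\bk_x\nabla\phi\cdot\nabla\phi_x+\bar q_x\phi\phi_x\big).
\]
By \eqref{coercive} and $|\la\pa_k\phi,\rho^i_x\ra|\le C\|\omega\nabla\phi\|$, the sum is at least $c\|\nabla\phi\|_{H^1}^2-C\|\omega\nabla\phi\|^2$. By \eqref{pointwise}, the last integral is bounded in absolute value by
\[
C\big(\|\omega\phi\|+\|\omega\nabla\phi\|+\delta\|\nabla\phi\|+\|\gamma\phi\|\big)\|\nabla\phi\|_{H^1}.
\]
Since $\|\gamma\phi\|^2\le C\delta G$, the bound \eqref{gradL} follows from \eqref{local-L}.
\end{proof}

The next lemma says that a phase boundary moves with the fluid, up to an error controlled by the viscous dissipation. We write \eqref{eq-pert}$_1$ as
\begin{equation}\label{phi-eq}
\phi_t+\br\dv\psi=f_1:=f_0-\dv(\phi u),
\end{equation}
where
\begin{equation}\label{f0}
f_0:=g-\br_x\psi_1=\sum_{i\in\IP}(\dot X_i-\psi_1)\rho^i_x+\sum_{i\in\IS}\dot X_i\rho^i_x-\sum_{i\in\IA}\rho^i_x\psi_1 .
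\end{equation}

\begin{lemma}\label{lem:shift}
For $i\in\IP$,
\begin{equation}\label{slip}
\|\omega_i(\dot X_i-\psi_1)\|\le C\|\nabla\psi\|+C\vt\sqrt\D .
\end{equation}
Moreover,
\begin{equation}\label{f1-est}
\|f_1\|_{H^2}+\|\phi_t\|_{H^1}\le C\|\nabla\psi\|_{H^1}+C\vt\sqrt\D .
\end{equation}
\end{lemma}

\begin{proof}
After an integration by parts, \eqref{shift-P} reads
\begin{align*}
\big\la\dot X_i-\psi_1,(\rho^i_x)^2\big\ra={}&\la\br\,\pa_x\psi_1,\rho^i_x\ra+\la(\br-\rho^i)_x\psi_1,\rho^i_x\ra\\
&+\la(s_i+\dot X_i-u_1)\phi,\rho^i_{xx}\ra-\sum_{l\ne i}\dot X_l\la\rho^l_x,\rho^i_x\ra .
\end{align*}
The first term is $O(\|\nabla\psi\|)$. The second is $O(\delta\|\omega\psi_1\|)$ by \eqref{almost-kernel}, and the third is $O(\vt\|\omega\phi\|)$. The product $\la\rho^l_x,\rho^i_x\ra$ is $O(\delta)$ for $l\in\IP\setminus\{i\}$ and $O(\delta_l^2)$ for $l\in\IS$. Now \eqref{slip} follows from \eqref{local-phi} and \eqref{Poincare} with $\chi=(\rho^i_x)^2$.

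By \eqref{slip}, the $H^2$-norm of the first sum in \eqref{f0} is bounded by the right-hand side of \eqref{f1-est}. The other two sums are $O(\sqrt{\delta\D})$ in $H^2$. Since $H^2$ is an algebra, \eqref{pointwise} and \eqref{local-phi} show that
\[
\dv(\phi u)=\psi\cdot\nabla\phi+\phi\dv\psi+\bu\phi_x+\bu_x\phi
\]
is $O(\vt\sqrt\D)$ in $H^2$. The bound on $\phi_t$ follows from \eqref{phi-eq}.
\end{proof}

\subsection{Relative entropy identity}

\begin{lemma}\label{lem:identity}
Let $\bar D=\pa_t+\bu\pa_x$. Then
\begin{equation}\label{identity}
\frac{d\mathcal E}{dt}+\int aS(\rho,\nabla\psi):\nabla\psi=I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&=\int(\bar Da)\eta+\int a_x\Big(\rho\psi_1\big(M-\bM+\tfrac12|\psi|^2\big)-B_1\bar D\phi-\big(S(\rho,\nabla\psi)\psi\big)_1\Big),\\
I_2&=\int a\bu_x\big(W(Z|\bZ)-\phi(M-\bM)-B_1\phi_x-\rho\psi_1^2\big)+\int a\,\mathcal T\cdot\bar D\bZ,\\
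I_3&=\int a\Big(g(M-\bM)+\frac\rho{\br}h\psi_1\Big),\qquad
I_4=\int a\rho\Big(\psi\cdot\mathcal V-\frac{Q\psi_1}{\br}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Since $M=W_\rho(Z)-\dv W_q(Z)$, for $\pa\in\{\pa_t,\pa_x\}$ we have
\[
\pa W(Z|\bZ)=\big(DW(Z)-DW(\bZ)\big)\cdot\pa(Z-\bZ)+\mathcal T\cdot\pa\bZ=(M-\bM)\pa\phi+\dv(B\,\pa\phi)+\mathcal T\cdot\pa\bZ .
\]
Therefore
\begin{align*}
\frac d{dt}\int aW(Z|\bZ)={}&\int(\bar Da+a\bu_x)W(Z|\bZ)+\int a\big((M-\bM)\bar D\phi+\mathcal T\cdot\bar D\bZ\big)\\
&-\int a_xB_1\bar D\phi-\int a\bu_xB_1\phi_x .
\end{align*}
From \eqref{eq-pert}$_2$ and the conservation of mass,
\begin{align*}
\frac d{dt}\int\frac a2\rho|\psi|^2={}&\int(\bar Da+a_x\psi_1)\frac\rho2|\psi|^2+\int(M-\bM)\big(a\dv(\rho\psi)+a_x\rho\psi_1\big)\\
&-\int aS(\rho,\nabla\psi):\nabla\psi-\int a_x\big(S(\rho,\nabla\psi)\psi\big)_1+\int a\rho\,\psi\cdot\mathcal R .
\end{align*}
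We add the two identities and substitute $\bar D\phi=g-\dv(\rho\psi)-\bu_x\phi$ in the term $a(M-\bM)\bar D\phi$. The terms $a(M-\bM)\dv(\rho\psi)$ cancel, and \eqref{identity} remains.
\end{proof}

\subsection{Decomposition of the right-hand side of \eqref{identity}}
The following quantities are negligible:
\begin{equation}\label{negl-1}
\int\gamma(\vt z_0+z_1)(z_0+z_1),\qquad\vt\int\omega^2(\phi^2+\psi_1^2+z_1^2),\qquad|\dot X_i|\int\gamma_i(\vt z_0+z_1)\quad(i\in\IS).
\end{equation}
This follows from the Cauchy--Schwarz inequality, $\gamma\le C\delta$, $\int_\R\gamma_i\,dx=\delta_i$ and \eqref{local-phi}. Furthermore, if $\|q\|_{L^1(\R)}\le C\Theta$, then
\begin{equation}\label{negl-2}
\int|q|z_0\le C\Theta\sup_x\|z_0(x,\cdot)\|_{L^2(\T^{d-1})}\le C\Theta\e_1^{1/2}\D^{1/4}\le C(\e_1^2\D+\Theta^{4/3}).
\end{equation}
By Lemma \ref{lem:interaction}, this applies to $q=Q$ and to $q=\gamma_i\mathbf 1_{\R\setminus J_i}$.

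Everywhere in $\Omega$ we have
\[
|M-\bM|\le C(|\phi|+z_1),\qquad|B|\le C(|\nabla\phi|+|\br_x\phi|),\qquad|W(Z|\bZ)|+|\mathcal T|\le C(\phi^2+|\nabla\phi|^2).
\]
On $J_i$ with $i\in\IA$, we have $\br=\rho_i^*+O(\delta)$, and the derivatives of $\br$ are $O(\delta)$. Hence there
\begin{equation}\label{frozen}
\begin{aligned}
M-\bM&=F''(\rho_i^*)\phi+O(\vt z_0+z_1),\\
W(Z|\bZ)&=\tfrac12F''(\rho_i^*)\phi^2+O\big((\vt z_0+z_1)(z_0+z_1)\big),\\
\mathcal T&=\big(\tfrac12F'''(\rho_i^*)\phi^2,0\big)+O\big((\vt z_0+z_1)(z_0+z_1)\big).
\end{aligned}
\end{equation}
By \eqref{negl-1} and \eqref{negl-2}, in the terms below that carry the factor $\gamma_i$ we may thus replace $a$ by $1$, $\rho$ and $\br$ by $\rho_i^*$, and the quantities in \eqref{frozen} by their leading parts. Note that $F''(\rho_i^*)=\cs_i^2/\rho_i^*$. The acoustic component transversal to the $i$-th wave is
\[
\zeta_i=\psi_1-\frac{\iota_i\cs_i}{\rho_i^*}\phi .
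\]

\noindent$\bullet$ (Estimate of $I_1$): By \eqref{weight}, $a_x=K\sum_{\IA}\iota_i\gamma_i$ and $\bar Da=-K\sum_{\IA}(\cs_i+O(\vt))\gamma_i$. The term $a_xB_1\bar D\phi$ is negligible, because $|a_x|\le C\delta$ and $\|B\|+\|\bar D\phi\|\le C\sqrt\D$ by \eqref{local-phi} and \eqref{f1-est}. The cubic and viscous terms are covered by \eqref{negl-1}. We are left with
\begin{equation}\label{I1}
I_1\simeq K\sum_{i\in\IA}\int\gamma_i\Big(\iota_i\cs_i^2\phi\psi_1-\frac{\rho_i^*\cs_i}2|\psi|^2-\frac{\cs_i^3}{2\rho_i^*}\phi^2\Big)=-K\sum_{i\in\IA}\frac{\rho_i^*\cs_i}2\int\gamma_i\big(\zeta_i^2+|\psi'|^2\big).
\end{equation}

\noindent$\bullet$ (Estimate of $I_2$): We have $\bar D\br_x=O(\gamma+\vt\omega^2)$ and
\[
\bu_x=\sum_{i\in\IA}\frac{\iota_i\cs_i+O(\delta)}{\br}\rho^i_x+O(\delta\omega^2),\qquad\bar D\br=-\sum_{i\in\IA}(\iota_i\cs_i+O(\vt))\rho^i_x+O(\vt\omega^2).
\]
The phase boundaries contribute only the terms with $\omega^2$. These are negligible by \eqref{negl-1}, since $\psi'$ does not occur in $I_2$. Using $p''=F''+\rho F'''$, we obtain
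\[
I_2\simeq-\sum_{i\in\IA}\int\iota_i\cs_i\rho^i_x\Big(\psi_1^2+\frac{p''(\rho_i^*)}{2\rho_i^*}\phi^2\Big).
\]
We insert $\phi=\iota_i\rho_i^*(\psi_1-\zeta_i)/\cs_i$ and use $\cs+\rho p''/(2\cs)=\rho\Gamma$. The coefficient of $\psi_1^2$ becomes $-\iota_i\rho_i^*\Gamma_i\rho^i_x$. This equals $k_i\gamma_i$ for a shock and $-k_i\gamma_i$ for a rarefaction. By Young's inequality,
\begin{equation}\label{I2}
I_2\preceq\sum_{i\in\IS}\frac{3k_i}2\int\gamma_i\psi_1^2-\sum_{i\in\IA}\frac{k_i}4\int\gamma_i\psi_1^2+C_*\sum_{i\in\IA}\int\gamma_i\zeta_i^2 .
\end{equation}

\noindent$\bullet$ (Estimate of $I_3$): The $i$-th wave contributes
\[
\dot X_i\int a\rho^i_x\Big(M-\bM+\frac\rho{\br}(s_i-\bu)\psi_1\Big).
\]
Let $i\in\IP$. Then $s_i-\bu=O(\delta)$ and $a(M-\bM)=L\phi+O(\vt(|\phi|+z_1))$. Also $|\la L\phi,\rho^i_x\ra|\le C\delta\|\omega\phi\|$ by \eqref{almost-kernel}. The contribution is therefore at most
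\[
C\vt|\dot X_i|\big(\|\omega\phi\|+\|\omega\psi_1\|+\|z_1\|\big)\le C\vt\D .
\]
For $i\in\IS$, it equals $\dot X_iY_i$ up to a negligible error, by \eqref{negl-1}--\eqref{frozen}. Thus
\begin{equation}\label{I3}
I_3\simeq-K\sum_{i\in\IS}\frac{Y_i^2}{\delta_i}.
\end{equation}

\noindent$\bullet$ (Estimate of $I_4$): The term with $Q$ is negligible by \eqref{negl-2}. Next,
\[
\rho\mathcal V=\dv\big(S(\rho,\nabla(\bu\eo))-S(\br,\nabla(\bu\eo))\big)-\frac\phi{\br}(\nu(\br)\bu_x)_x\eo .
\]
After an integration by parts, the first part contributes at most $C\int|\bu_x||\phi|(|\nabla\psi|+\gamma|\psi|)$. For the second part, differentiating $\bu=\bar m/\br$ and using $\bar m=O(\delta)$ gives
\[
|(\nu(\br)\bu_x)_x|\le C\delta(\gamma+\omega^2)+C\sum_{i\in\IA\setminus\IS}|m^i_{xx}|,
\]
and the last sum is $O(\Theta)$ in $L^1(\R)$. By \eqref{negl-1} and \eqref{negl-2}, we conclude that $I_4\simeq0$.

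\subsection{Estimate of the leading order terms}\label{sec:leading}
It remains to control the first sum in \eqref{I2}. We use the inequality
\begin{equation}\label{KV}
\int_0^1\Big|f-\int_0^1f\Big|^2d\mathsf y\le\frac12\int_0^1\mathsf y(1-\mathsf y)|f'|^2\,d\mathsf y,
\end{equation}
which holds whenever the right-hand side is finite \cite[Lemma 2.9]{KV21}. As in \cite{HKK23}, we localize it, so that each shock uses only the dissipation in its own interval.

Let $i\in\IS$, and let $\psi_1^\circ(x)$ be the $y$-average of $\psi_1$. Let $f$ be the continuous function that equals $\psi_1^\circ$ on the half-line $J_i$ and is constant outside. Then $\int\gamma_i|\psi_1-\psi_1^\circ|^2\le C\delta\|\nabla\psi\|^2$, and
\[
\int_{\R\setminus J_i}\gamma_i\big(f^2+(\psi_1^\circ)^2\big)\le C\Theta\|\psi_1^\circ\|_{L^\infty}^2\le C\Theta\e_1\sqrt\D .
\]
Both quantities are negligible. We apply \eqref{KV} to $f$ in the variable $\mathsf y$ of Lemma \ref{lem:shock}. By \eqref{logistic},
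\[
k_i\int\gamma_if^2\le\Big(\frac12+C\delta\Big)\int_{J_i}\nu_i|\pa_x\psi_1^\circ|^2+\frac{k_i}{\delta_i}\Big(\int\gamma_if\Big)^2 .
\]
Jensen's inequality in $y$, applied to the nonnegative quadratic form $S(\rho_i^*,A):A$, gives
\[
\int_{J_i}\nu_i|\pa_x\psi_1^\circ|^2\le\int_{J_i}S(\rho_i^*,\nabla\psi):\nabla\psi\simeq\int_{J_i}S(\br,\nabla\psi):\nabla\psi .
\]
Finally, $|Y_i|=\cs_i|\int\gamma_i(2\psi_1-\zeta_i)|$, so that
\[
\frac1{\delta_i}\Big(\int\gamma_if\Big)^2\le\frac2{\delta_i}\Big(\int\gamma_i\psi_1\Big)^2+2\int\gamma_i(f-\psi_1^\circ)^2\preceq C_*\Big(\frac{Y_i^2}{\delta_i}+\int\gamma_i\zeta_i^2\Big).
\]
The intervals $J_i$ are disjoint, and therefore
\begin{equation}\label{leading}
\sum_{i\in\IS}\frac{3k_i}2\int\gamma_i\psi_1^2\preceq\frac34\int S(\br,\nabla\psi):\nabla\psi+C_*\sum_{i\in\IS}\Big(\frac{Y_i^2}{\delta_i}+\int\gamma_i\zeta_i^2\Big).
\end{equation}
We now fix $K$ so large that half of the right-hand sides of \eqref{I1} and \eqref{I3} absorbs the terms with $C_*$ in \eqref{I2} and \eqref{leading}.

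\subsection{Proof of Lemma \ref{lem:main}}
The viscous term in \eqref{identity} equals $\int S(\br,\nabla\psi):\nabla\psi$ up to a negligible error. Combining \eqref{I1}--\eqref{I3} and \eqref{leading}, we get
\[
\frac{d\mathcal E}{dt}+\frac14\int S(\br,\nabla\psi):\nabla\psi+c\sum_{i\in\IA}\int\gamma_i\big(|\psi|^2+\zeta_i^2\big)+c\sum_{i\in\IS}\frac{Y_i^2}{\delta_i}\preceq0 .
\]
By \eqref{Korn} and \eqref{shift-S}, the last three terms dominate $c\D_0$. Taylor's formula gives
\[
\mathcal E=\frac12\int\br|\psi|^2+\frac12\la L\phi,\phi\ra+O(\vt)\big(\|\phi\|_{H^1}^2+\|\psi\|^2\big),
\]
so the equivalence follows from \eqref{coercive} and \eqref{orth}.\qed

\section{High-order estimates and local decay}\label{sec:5}

The error in Lemma \ref{lem:main} involves all of $\D$, whereas the lemma controls only $\D_0$. The next three lemmas supply the missing terms: $\nabla\phi$, the highest derivatives, and the velocity at the phase boundaries.

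We first write \eqref{eq-pert}$_2$ as
\begin{equation}\label{psi-eq}
\psi_t+\nabla L\phi-\br^{-1}\dv S(\br,\nabla\psi)=f_2,
\end{equation}
where, with $\mathcal N=M-\bM-L\phi$,
\[
f_2=-u\cdot\nabla\psi-\nabla\mathcal N+\big(\rho^{-1}\dv S(\rho,\nabla\psi)-\br^{-1}\dv S(\br,\nabla\psi)\big)+\mathcal R .
\]
The remainder $\mathcal N$ is a linear combination of $\phi^2$, $\phi\phi_x$, $|\nabla\phi|^2$ and $\phi\Delta\phi$, whose coefficients are smooth functions of $(\br,\br_x,\br_{xx},\phi)$. In $\nabla\mathcal N$ and $\nabla^2\mathcal N$, a term with no derivative of $\phi$ contains a derivative of $\br$. By \eqref{pointwise}, the function $f_2-\mathcal R$ and its gradient are therefore bounded pointwise by
\[
C\vt\Big(\sum_{k=1}^4|\nabla^k\phi|+\sum_{k=1}^3|\nabla^k\psi|+(\gamma+\omega^2)|\phi|\Big)+Cz_1^2 .
\]
The embedding $H^1\subset L^4$ gives $\|z_1^2\|\le C\e_1\sqrt\D$. The function $\mathcal R+Q\eo/\br$ and its gradient are bounded by
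\begin{equation}\label{R-est}
C(\gamma+\delta\omega^2)(|\phi|+|\psi_1|+z_1)+C\sum_{i\in\IS}|\dot X_i|\gamma_i+C\delta\sum_{i\in\IP}|\dot X_i|\omega_i^2 .
\end{equation}
With \eqref{Q-est} and \eqref{local-phi}, we arrive at
\begin{equation}\label{f2-est}
\|f_2\|_{H^1}\le C\big(\vt\sqrt\D+\Theta\big).
\end{equation}
Since $\|\nabla L\phi\|\le C\sqrt\D$, the bound on $(\phi_t,\psi_t)$ in Proposition \ref{prop:apriori} follows from \eqref{f1-est}, \eqref{psi-eq} and \eqref{f2-est}.

\begin{lemma}\label{lem:K}
The functional $\mathcal K=\la\psi,\nabla L\phi\ra$ satisfies
\[
\frac{d\mathcal K}{dt}+c\|\nabla\phi\|^2\preceq C\|\nabla\psi\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Let $L_t\phi=-\dv(\bk_t\nabla\phi)+\bar q_t\phi$. By \eqref{psi-eq},
\[
\frac{d\mathcal K}{dt}+\|\nabla L\phi\|^2=\big\la\br^{-1}\dv S(\br,\nabla\psi)+f_2,\nabla L\phi\big\ra-\la\dv\psi,L\phi_t\ra-\la\dv\psi,L_t\phi\ra .
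\]
The first term is at most $\frac12\|\nabla L\phi\|^2+C\|\nabla\psi\|_{H^1}^2+C\|f_2\|^2$. The second is at most $C\|\nabla\psi\|_{H^1}\|\phi_t\|_{H^1}$. For the third, \eqref{pointwise} and \eqref{local-phi} give $\|L_t\phi\|\le C\vt\sqrt\D$. We conclude by \eqref{f1-est}, \eqref{f2-est} and \eqref{gradL}.
\end{proof}

\begin{lemma}\label{lem:H}
There is a functional $\mathcal H$, equivalent to $\|\nabla^3\phi\|^2+\|\nabla^2\psi\|^2$, such that
\[
\frac{d\mathcal H}{dt}+c\big(\|\nabla^4\phi\|^2+\|\nabla^3\psi\|^2\big)\preceq C\big(\|\nabla\phi\|^2+\|\nabla\psi\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $(\Phi,\Psi)=\pa_k\pa_l(\phi,\psi)$. We differentiate \eqref{phi-eq} and \eqref{psi-eq} twice and multiply the second equation by $\br$. This gives
\begin{equation}\label{linear}
\Phi_t+\dv(\br\Psi)=g_1,\qquad\br\Psi_t-\br\nabla\dv(\bk\nabla\Phi)-\dv S(\br,\nabla\Psi)=g_2 .
\end{equation}
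Apart from $\pa_k\pa_lf_1$, the function $g_1$ contains only $\nabla\psi$ and $\nabla^2\psi$. The expression $\pa_k\pa_lL\phi+\dv(\bk\nabla\Phi)$ is of order three in $\phi$, and the coefficient of $\phi$ itself is $O(\gamma+\omega^2)$. The viscous commutator contains the derivatives of $\psi$ of orders one to three, with Lipschitz coefficients. By \eqref{local-phi}, \eqref{f1-est} and \eqref{f2-est},
\[
\|g_1\|^2+\|g_2\|_{H^{-1}}^2\preceq C\big(\|\nabla\phi\|_{H^2}^2+\|\nabla\psi\|_{H^1}^2\big).
\]
We apply Lemma \ref{lem:linear} of Appendix \ref{app:B} and sum over $k$ and $l$. The intermediate derivatives are removed by the interpolation inequality
\begin{equation}\label{interp}
\|\nabla\phi\|_{H^2}^2\le\tau\|\nabla^4\phi\|^2+C_\tau\|\nabla\phi\|^2,\qquad\|\nabla\psi\|_{H^1}^2\le\tau\|\nabla^3\psi\|^2+C_\tau\|\nabla\psi\|^2,
\end{equation}
valid for every $\tau>0$.
\end{proof}

\begin{lemma}\label{lem:M}
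Let $\theta=\sigma^{-1}\sum_{i\in\IP}\tanh(\sigma(x-\xi_i))$ and $\mathcal M=\int\theta\phi\psi_1/\br$. Then
\[
-\frac{d\mathcal M}{dt}+c\Big(\|\omega\psi_1\|^2+\sum_{i\in\IP}\dot X_i^2\Big)\preceq C\big(\D_0+\|\nabla\phi\|_{H^1}^2\big).
\]
\end{lemma}

\begin{proof}
Set $b=\theta/\br$ and $\D_1=\D_0+\|\nabla\phi\|_{H^1}^2$. We have $\theta_x=\sum_{\IP}\omega_i^2\ge\frac12\omega^2$ and
\[
|b|\le C,\qquad|b_x|\le C(\gamma+\omega^2),\qquad|b_t+u_1b_x|\le C(\gamma+\vt\omega^2).
\]
By \eqref{local-phi}, $\int(\gamma+\omega^2)\phi^2\le C\D_1$. The equations \eqref{eq-pert} imply
\[
(\phi\psi_1)_t+\dv(\phi\psi_1u)=-\br\psi_1\dv\psi+f_0\psi_1-\phi(M-\bM)_x+\frac\phi\rho\big(\dv S(\rho,\nabla\psi)\big)_1+\phi\mathcal R_1 .
\]
Notice that the cubic term $\phi\psi_1\dv\psi$ has cancelled. We multiply by $b$ and integrate. The left-hand side gives $\frac d{dt}\mathcal M-\int(b_t+u_1b_x)\phi\psi_1$, and the last integral is $O(G)$ up to a negligible error. We treat the five terms on the right in turn.

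\smallskip
\noindent$\bullet$ (First term): Since $\dv_y\psi'$ has zero $y$-average,
\[
-\int\theta\psi_1\dv\psi=\frac12\int\theta_x\psi_1^2-\int\theta(\psi_1-\psi_1^\circ)\dv_y\psi'\ge\frac14\|\omega\psi_1\|^2-C\|\nabla\psi\|^2 .
\]

\noindent$\bullet$ (Second term): By \eqref{f0} and \eqref{slip},
\[
\Big|\int bf_0\psi_1\Big|\le C\sum_{i\in\IP}\|\omega_i(\dot X_i-\psi_1)\|\|\omega\psi_1\|+C\D_0\preceq\frac18\|\omega\psi_1\|^2+C\D_0 .
\]

\noindent$\bullet$ (Third term): We have $M-\bM=F'(\rho)-F'(\br)+M_{\rm cap}$, where
\[
|M_{\rm cap}|\le C\big(|\nabla\phi|+|\nabla^2\phi|+(\gamma+\omega^2)|\phi|\big).
\]
After an integration by parts, $M_{\rm cap}$ contributes $\int(b\phi)_xM_{\rm cap}=O(\D_1)$. Furthermore,
\[
\phi\,\big(F'(\rho)-F'(\br)\big)_x=\pa_x\int_0^\phi rF''(\br+r)\,dr+O(|\br_x|\phi^2).
\]
So the other part contributes at most $C\int(|b_x|+|\br_x|)\phi^2\le C\D_1$.

\smallskip
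\noindent$\bullet$ (Fourth and fifth terms): Since $|\nabla(b\phi/\rho)|\le C(|\nabla\phi|+(\gamma+\omega^2)|\phi|)$, the viscous term is $O(\D_1)$ after an integration by parts. By \eqref{R-est}, \eqref{negl-1} and \eqref{negl-2}, $\int|b\phi\mathcal R_1|\preceq C\D_0$.

\smallskip
Altogether, $-\frac d{dt}\mathcal M+\frac18\|\omega\psi_1\|^2\preceq C\D_1$. Finally, \eqref{slip} gives $\dot X_i^2\preceq C(\|\omega\psi_1\|^2+\|\nabla\psi\|^2)$ for $i\in\IP$.
\end{proof}

We can now finish the proof of Proposition \ref{prop:apriori}.

\medskip
\noindent$\bullet$ (Step 1): We add Lemma \ref{lem:K} and $\tau_1$ times Lemma \ref{lem:H}, where $\tau_1>0$ is so small that the term $\|\nabla\phi\|^2$ on the right is absorbed. Then we apply \eqref{interp} with $\tau$ much smaller than $\tau_1$. The result is
\[
\frac d{dt}(\mathcal K+\tau_1\mathcal H)+c\big(\|\nabla\phi\|_{H^3}^2+\|\nabla\psi\|_{H^2}^2\big)\preceq C\|\nabla\psi\|^2 .
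\]

\noindent$\bullet$ (Step 2): Adding a small multiple $\tau_2$ of Lemma \ref{lem:M}, we obtain
\[
\frac d{dt}(\mathcal K+\tau_1\mathcal H-\tau_2\mathcal M)+c\D\preceq C\D_0 .
\]

\noindent$\bullet$ (Step 3): Let $\mathcal L=A\mathcal E+\mathcal K+\tau_1\mathcal H-\tau_2\mathcal M$ with a large constant $A$. Since $|\mathcal K|+|\mathcal M|\le C\|\psi\|\|\phi\|_{H^3}$, the functional $\mathcal L$ is equivalent to $E^2$. By Lemma \ref{lem:main} and Step 2,
\[
\frac{d\mathcal L}{dt}+c\D\le C\big(\vt\D+\Theta^{4/3}\big).
\]
The constants do not depend on $\delta$ or $\e_1$. We choose $\delta_*$ and $\e_1$ so small that $C\vt\le c/2$, and integrate in time. Since $\int_0^\infty\Theta^{4/3}dt=4\delta^{1/3}$, this gives \eqref{apriori}.\qed

\appendix

\section{Proofs of Lemmas \ref{lem:pb}--\ref{lem:shock} and Proposition \ref{prop:RP}}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:pb}]
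This is a Melnikov argument; compare \cite{B99}. Along solutions of \eqref{TW},
\[
\mathsf H(\rho,\rho'):=\frac{\frac12\kappa(\rho)(\rho')^2-F(\rho)-\Pi}{\rho}+\frac{j^2}{2\rho^2}\qquad\text{satisfies}\qquad\mathsf H'=j\nu(\rho)\big((1/\rho)'\big)^2 .
\]
For $j=\Pi=0$, the points $\alpha$ and $\beta$ are hyperbolic saddles. By (H1), they are joined by the strictly monotone solution $R_0$ of $\frac12\kappa(R_0)(R_0')^2=F(R_0)$. For small $(j,\Pi)$ the saddles persist as the solutions $r^\pm(j,\Pi)$ of $p(r)+j^2/r=\Pi$. These are critical points of $\mathsf H(\cdot,0)$.

The branches of the unstable manifold of $r^-$ and of the stable manifold of $r^+$ that are close to $R_0$ reach the line $\rho=\frac12(\alpha+\beta)$ monotonically and transversally. Let $\mathsf D(j,\Pi)$ be the difference of the values of $\mathsf H$ at the two intersection points. It is a smooth function, and a monotone connection exists exactly when it vanishes. We have
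\[
\mathsf D=\mathsf H(r^-,0)-\mathsf H(r^+,0)+j\mathsf I(j,\Pi),
\]
where $\mathsf I$ is the integral of $\nu((1/\rho)')^2$ along the two half-orbits. The function $\mathsf I$ is continuous and positive. With $b_0=1/\alpha-1/\beta$, we find $\pa_j\mathsf D=\mathsf I(0,0)$ and $\pa_\Pi\mathsf D=-b_0$ at the origin. The implicit function theorem gives $\Pi(j)$, with $\Pi'(0)=\mathsf I(0,0)/b_0$, and $b_0$ has the sign of $\beta-\alpha$.

The first two bounds follow from the stable manifold theorem with parameters. The third follows from $R_jM[R_j]'=\big(j\nu(R_j)(1/R_j)'-j^2/R_j\big)'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rare}]
Along the rarefaction curve, the derivative of the characteristic speed with respect to $\rho$ is $\iota_i\Gamma\ne0$. Hence $V^i$ is a smooth function of $w$, with $\iota_i\Gamma(\rho^i)\rho^i_x=w_x\ge0$ and $V^i_t=-wV^i_x$. So it suffices to estimate $w$, and we may assume $\delta_i>0$.

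Write $x=\xi+tw_0(\xi)$ and $J=1+tw_0'(\xi)$. Then $\pa_x=J^{-1}\pa_\xi$, $w_x=w_0'/J$ and $w_{xx}=w_0''/J^3$. The functions $w_0''/w_0'$, $J_\xi/J$ and $1/J$ are bounded together with their $\xi$-derivatives, uniformly in $t$. By induction, $|\pa_x^kw|\le Cw_0'/J^3\le Cw_x$ for $2\le k\le6$. Since $w_0'$ is comparable to $\delta_ie^{-2|\xi-x_i|}$,
\[
w_x\le C\Theta,\qquad\int_\R\frac{w_0'}{J^3}\,dx=\int_\R\frac{w_0'}{J^2}\,d\xi\le C\int_0^{\delta_i}\frac{dr}{(1+ctr)^2}\le C\Theta .
\]
Finally, $|\xi-x_i|\ge\operatorname{dist}(x-x_i,[w_lt,w_rt])$. The lemma follows by the chain rule.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shock}]
We use the center manifold reduction of \cite{MP85}. Let $r_l,r_r$ be the end densities. The jump conditions determine $j$ and $\Pi$ as smooth functions of $(r_l,r_r)$, with $j=-\iota_i\rho_i^*\cs_i+O(\delta)$. Moreover,
\[
p(\rho)+\frac{j^2}\rho-\Pi=(\rho-r_l)(\rho-r_r)\,\mathsf q(\rho,r_l,r_r),\qquad\mathsf q(\rho_i^*,\rho_i^*,\rho_i^*)=\cs_i\Gamma_i,
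\]
with $\mathsf q$ smooth. Regard \eqref{TW} as a planar system with parameters $r_l,r_r$. At $\rho=r_l=r_r=\rho_i^*$, its eigenvalues are $0$ and $j\nu/(\rho^3\kappa)\ne0$. There is thus a center manifold $\rho'=\mathsf h(\rho,r_l,r_r)$, of any prescribed finite smoothness, which contains all nearby equilibria. Consequently $\mathsf h=(\rho-r_l)(\rho-r_r)\tilde{\mathsf h}$.

We insert $\rho'=\mathsf h$ and $\rho''=\mathsf h_\rho\mathsf h$ in \eqref{TW}, divide by $(\rho-r_l)(\rho-r_r)$, and evaluate at the base point. This gives $\tilde{\mathsf h}=\iota_i\rho_i^*\Gamma_i/\nu_i$ there. The Lax condition is $\iota_i\Gamma_i(r_r-r_l)<0$, so $\rho'=\mathsf h$ has a monotone solution from $r_l$ to $r_r$, and \eqref{logistic} holds. The remaining bounds follow by integrating \eqref{logistic} and by differentiating $\rho'=\mathsf h$, since $|\mathsf h|+|\mathsf h_\rho|\le C\delta_i$ along the profile.
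\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:RP}]
The states to the right of a weak $1$-wave with left state $U_-$ satisfy $u=u_--\mathsf w(\rho;\rho_-)$. The states to the left of a weak $2$-wave with right state $U_+$ satisfy $u=u_++\mathsf w(\rho;\rho_+)$. The Lax curve $\mathsf w$ is $C^1$ in both variables, with $\mathsf w=0$ and $\pa_\rho\mathsf w=\cs/\rho>0$ on the diagonal. By Lemma \ref{lem:pb}, $(r^\pm)'(0)=\Pi'(0)/p'(r^\pm(0))$ has the sign of $b_0=1/\alpha-1/\beta$.

Let $N=1$. Eliminating $s_1$ with the help of $u=s_1+j/\rho$, we obtain one equation for $j$:
\[
j\Big(\frac1{r^-(j)}-\frac1{r^+(j)}\Big)+\mathsf w(r^-(j);\rho_-)+\mathsf w(r^+(j);\rho_+)=u_--u_+ .
\]
At equilibrium, the $j$-derivative of each term on the left has the sign of $b_0$. The implicit function theorem gives a unique small solution, and $j=O(\delta)$.

For $N=0$, the equation $\mathsf w(\rho_m;\rho_-)+\mathsf w(\rho_m;\rho_+)=u_--u_+$ has a unique solution $\rho_m=\alpha+O(\delta)$.

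Let $N=2$. The two boundaries share the state near $\beta$, and $r^+$ is injective. Hence they are mirror images with the same $j$, and $s_2-s_1=2j/r^+(j)$. The equation for $j$ is
\[
2j\Big(\frac1{r^-(j)}-\frac1{r^+(j)}\Big)+\mathsf w(r^-(j);\rho_-)+\mathsf w(r^-(j);\rho_+)=\mathsf w(\rho_m;\rho_-)+\mathsf w(\rho_m;\rho_+).
\]
Again there is a unique small solution $j=O(\delta)$. Comparing the two sides at $j=0$ shows that it has the sign of $b_0(\rho_m-\alpha)$. So $s_1<s_2$ holds exactly when $\rho_m$ is metastable.

Finally, three consecutive boundaries would all have the same parameter $j$. A pair enclosing the phase $\beta$ separates only if $j>0$. By the same computation, a pair enclosing the phase $\alpha$ separates only if $j<0$. These conditions are incompatible.
\end{proof}

\section{A linear estimate and proof of Proposition \ref{prop:local}}\label{app:B}

\begin{lemma}\label{lem:linear}
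Let $\br$ take values in a compact subset of $I$, with $\br_t$ and $\br_x$ bounded. For a small constant $\tau_0>0$, the functional
\[
\mathcal H[\Phi,\Psi]=\int\Big(\frac{\br}2|\Psi|^2+\frac{\bk}2|\nabla\Phi|^2+\tau_0\br\,\Psi\cdot\nabla\Phi\Big)
\]
is equivalent to $\|\Psi\|^2+\|\nabla\Phi\|^2$. Solutions of \eqref{linear} in $L^2_t(H^2\times H^1)\cap H^1_t(L^2\times H^{-1})$ satisfy
\[
\frac d{dt}\mathcal H[\Phi,\Psi]+c\big(\|\nabla^2\Phi\|^2+\|\nabla\Psi\|^2\big)\le C\mathsf R^2,\qquad\mathsf R:=\|\nabla\Phi\|+\|\Psi\|+\|g_1\|+\|g_2\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
We test the first equation with $-\dv(\bk\nabla\Phi)$ and the second with $\Psi$. The capillary terms cancel, and \eqref{Korn} gives
\[
\frac12\frac d{dt}\int\big(\br|\Psi|^2+\bk|\nabla\Phi|^2\big)+c\|\nabla\Psi\|^2\le C\mathsf R\|\nabla^2\Phi\|+C\mathsf R^2 .
\]
Next,
\begin{align*}
\frac d{dt}\int\br\,\Psi\cdot\nabla\Phi={}&-\la\dv(\bk\nabla\Phi),\dv(\br\nabla\Phi)\ra-\int S(\br,\nabla\Psi):\nabla^2\Phi\\
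&+\la g_2+\br_t\Psi,\nabla\Phi\ra+\la\dv(\br\Psi),\dv(\br\Psi)-g_1\ra .
\end{align*}
Since $\|\Delta\Phi\|=\|\nabla^2\Phi\|$, the right-hand side is at most $-c\|\nabla^2\Phi\|^2+C\|\nabla\Psi\|^2+C\mathsf R^2$. We add $\tau_0$ times this inequality to the previous one and apply Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Consider \eqref{linear} with $\br=\underline\rho$. Equip $H^1\times L^2$ with the inner product associated with $\mathcal H[\Phi,\Psi]+\|\Phi\|^2$. The computation above shows that the spatial operator defines a bounded form on $H^2\times H^1$ which satisfies G\aa rding's inequality. By the theorem of J.-L. Lions on variational parabolic problems, \eqref{linear} is uniquely solvable for data in $H^1\times L^2$ and sources in $L^2_t(L^2\times H^{-1})$. Taking difference quotients twice, we see that the solution operator maps data in $H^3\times H^2$ and sources in $L^2(0,T;H^2\times H^1)$ boundedly into $\mathcal X_T$, uniformly for $T\le1$.

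The difference $(\rho-\underline\rho,u-\underline u\eo)$ solves \eqref{linear} with a source made of three parts. The first is a fixed element of $H^2\times H^1$. The second is linear and bounded from $H^3\times H^2$ to $H^2\times H^1$. In $L^2(0,T;H^2\times H^1)$, these two parts gain a factor $\sqrt T$. The third part is at least quadratic. By the product estimates used for \eqref{f1-est} and \eqref{f2-est}, it maps the ball of small radius $r$ in $\mathcal X_T$ into $L^2(0,T;H^2\times H^1)$, with Lipschitz constant $O(r)$. The contraction principle gives a solution when $r$, and then $\e_2$ and $T_0$, are small. The same Lipschitz estimate on short time intervals gives uniqueness.
\end{proof}

\end{document}
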